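\documentclass[10pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}[theorem]{Assumption}
\newcommand{\eps}{\varepsilon}
\newcommand{\si}{\sigma}
\newcommand{\la}{\lambda}
\newcommand{\vt}{\vartheta}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ddt}{\tfrac{\mathrm{d}}{\mathrm{d}t}}
\newcommand{\sL}{\mathrm{L}}
\newcommand{\sM}{\mathrm{M}}
\newcommand{\sR}{\mathrm{R}}
\newcommand{\RS}{u^{\mathrm{RS}}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}

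\begin{document}

\title{Nucleation and global stability of fronts\\ in convex FPU-type chains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study infinite FPU-type chains with a convex potential whose force has one convex-concave turning point. Herrmann and Rademacher constructed supersonic fronts in such chains, and predicted from simulations that they nucleate from step data as part of a nonclassical Riemann solver. We prove this for Riemann problems whose predicted solution consists of rarefaction waves and weak conservative shocks. The chain stays within bounded $\ell^2$-distance of the self-similar solution for all times, and each shock layer converges to a front. We also show that weak fronts are asymptotically stable under finite-energy perturbations of any size, and that no disturbance invades the state ahead of such a front faster than the front does. The proofs rest on a weighted relative energy that decreases however large the solution is.
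\end{abstract}

\noindent Keywords: \emph{Fermi-Pasta-Ulam chain}, \emph{Riemann problem}, \emph{conservative shocks}, \emph{global stability}, \emph{relative energy}

\medskip\noindent MSC (2020): 37K60, 37K45, 35L67, 74J40

\section{Introduction}

An FPU-type chain consists of identical atoms, indexed by $\alpha\in\mathbb{Z}$, which interact with their two neighbours through a potential $\Phi$. Writing $u_\alpha=(r_\alpha,v_\alpha)$ for distances and velocities, the equations of motion are
\begin{equation}\label{e:FPU}
\dot r_\alpha=v_{\alpha+1}-v_\alpha,\qquad \dot v_\alpha=\Phi'(r_\alpha)-\Phi'(r_{\alpha-1}).
\end{equation}
Their formal continuum limit is the p-system
\begin{equation}\label{e:p}
r_t=v_x,\qquad v_t=\Phi'(r)_x .
\end{equation}
Classical shocks of \eqref{e:p} dissipate energy, while the chain conserves it. The p-system therefore does not tell what the atoms do at a discontinuity. The basic test is the Riemann problem, in which $u_\alpha(0)=u_\sL$ for $\alpha<0$ and $u_\alpha(0)=u_\sR$ for $\alpha\ge0$.

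For the integrable Toda chain this problem has been analysed by inverse scattering \cite{VDO91,DKKZ96,EMT18}. Rarefaction waves persist, and shocks are replaced by expanding zones of oscillations, called dispersive shocks. Herrmann and Rademacher \cite{HR10a} found numerically that a third kind of wave appears when $\Phi'$ is convex-concave. It is a sharp, supersonic, energy conserving shock, and it forms even from data that are far from it. They proposed a Riemann solver built on these \emph{conservative shocks}. In \cite{HR10b} they proved that each such shock is realised by a \emph{front}, that is, a monotone travelling wave $u_\alpha(t)=U(\alpha-\si t)$ with constant limits $u_\pm$. Small fronts had been obtained by Iooss \cite{Ioo00}, and non-convex potentials are treated in \cite{Her11}.

These existence results leave open whether the dynamics selects the fronts. The closest rigorous result we know in the literature is due to Norton and Wayne \cite{NW23}. For a quartic potential they approximate long waves of amplitude $\eps$ by the defocusing modified KdV equation, and deduce metastability of small fronts for times of order $\eps^{-3}|\log\eps|$. Numerical evidence for stability is given in \cite{VT24}. The asymptotic stability theorems for solitary waves in \cite{FP04,Miz09,HM19} concern small perturbations. A theory of that kind cannot explain nucleation, because on the scale of the front a step is not a small perturbation.

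\medskip
We work with forces that have a single, nondegenerate, convex-concave turning point, which we place at $r=0$.

\begin{assumption}\label{a:main}
The potential $\Phi\in C^5(\R)$ satisfies $\Phi''>0$, $\ r\,\Phi'''(r)<0$ for $r\neq0$, and $\Phi^{(4)}(0)<0$.
\end{assumption}

An example is the force $\Phi'(r)=\frac1{16}(r+\arctan r)$ simulated in \cite{HR10a}. Since $\Phi'$ is globally Lipschitz, \eqref{e:FPU} generates a global flow on $\ell^\infty$, and all solutions below belong to this flow. We call a conservative shock \emph{weak} if the distance $r_+$ ahead of it satisfies $0<|r_+|\le\eps_0$. A self-similar solution of \eqref{e:p} made of rarefaction waves and weak conservative shocks is called a \emph{cold Riemann solution}; the precise definitions are in \S\ref{s:shocks}. Our main result reads as follows.

\begin{theorem}\label{t:main}
Under Assumption \ref{a:main} there is $\eps_0>0$, depending only on $\Phi$, with the following properties. In the first two parts, $U$ is a monotone front with speed $\si>0$ that corresponds to a weak conservative shock.
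\begin{enumerate}
\item \emph{Global stability.} If $u(0)-U\in\ell^2$, then there is a $C^1$-function $X$ with $\dot X(t)\to\si$ such that $u(t)-U(\cdot-X(t))$ is bounded in $\ell^2$ for $t\geq0$ and
\[
\lim_{t\to\infty}\sum_{\alpha\ge X(t)-L}|u_\alpha(t)-U(\alpha-X(t))|^2=0\qquad\text{for every }L .
\]
\item \emph{Sharp speed limit.} If $u(0)$ is bounded and equals $u_+$ for all large $\alpha$, then there are $C,\kappa,\alpha_0>0$ with
\[
|u_\alpha(t)-u_+|\le Ce^{-\kappa(\alpha-\si t)}\qquad\text{for all }t\ge0,\ \alpha\ge\si t+\alpha_0 .
\]
Moreover, there is a profile $U_\infty$, which is either the constant $u_+$ or a translate of $U$, such that
\[
\lim_{t\to\infty}\sum_{\alpha\ge \si t-L}|u_\alpha(t)-U_\infty(\alpha-\si t)|^2=0\qquad\text{for every }L .
\]
\item \emph{Riemann problem.} Let $\RS(x/t)$ be a cold Riemann solution, and let $u(0)$ agree with its step data at all but finitely many sites. Then
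\[
\sup_{t>0}\ \sum_{\alpha\in\mathbb{Z}}|u_\alpha(t)-\RS(\alpha/t)|^2<\infty ,
\]
and at each shock of $\RS$ the solution converges to a front in the sense of part 2.
\end{enumerate}
\end{theorem}

Some comments on the scope of the theorem are in order.
\begin{enumerate}
\item No smallness is assumed for the perturbations. In part 2 the disturbance may have infinite energy.
\item Part 3 gives strong convergence to $\RS$ under the hyperbolic scaling of space and time. If a shock is present, the limit is not the classical entropy solution of \eqref{e:p}. In the language of \cite{LeF02}, Newton's equations select the nonclassical solution whose kinetic relation is zero dissipation.
\item The rarefaction waves may be strong. For the example above and small $r_\sL,r_\sR\ne0$, part 3 covers every velocity jump $v_\sR-v_\sL$ outside an interval of length $O(|r_\sL|+|r_\sR|)$.
\item For small Riemann data only the behaviour of $\Phi$ near the turning point matters, see Corollary \ref{c:local}. This includes the classical force $\Phi'(r)=r-r^3$.
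\end{enumerate}
We do not treat strong fronts, and $\eps_0$ comes from a compactness argument. For Riemann data that are expected to produce dispersive shocks we obtain only part 2, and do not decide which of its alternatives occurs.

\medskip
The proof uses the relative energy of Dafermos and DiPerna \cite{Daf79,DiP79} together with a weight and a time-dependent shift. This combination is the $a$-contraction method, developed for large perturbations of weak viscous shocks by Kang and Vasseur \cite{KV21}; see \cite{CEKS26} for shocks with both viscosity and dispersion. In those works the good terms rely on viscosity. The chain has none, and its role must be taken by the energy flux across the weight, as in the small-data estimates of \cite{Miz09,BK15}. The main steps are these.
\begin{enumerate}
\item We weight the kinetic energy by the reciprocal of the velocity profile of the front, and the potential energy by the reciprocal of its force profile. The rate of decrease is then exactly a discrete Dirichlet form plus an on-site term.
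\item For weak fronts this expression tends to a perfect square. The underlying fact is that solutions of $w_t+w_{xxx}-6w^2w_x+2w_x=0$ formally satisfy
\[
\ddt\int e^{2x}(w-1)^2\dd x=-6\int e^{2x}(w_x+w^2-1)^2\dd x .
\]
The right-hand side contains the Miura map, whose connection with the stability of the kink $\tanh x$ under small perturbations is exploited in \cite{MV03,BK15}.
\item We transfer this positivity to all states of the lattice. No approximation of the dynamics is involved, so the estimate holds for all times. Parts 1 and 2 follow.
\item The speed limit bounds the energy available behind a shock. A second weight, adapted to rarefaction waves, then yields part 3.
\end{enumerate}
In \S\ref{s:set} we describe the Riemann solutions and the weak fronts. The first two parts of Theorem \ref{t:main} are proved in \S\ref{s:main}, and the third in \S\ref{s:riemann}.

\section{Shocks, relative energy and weak fronts}\label{s:set}

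After rescaling $r$, $v$ and $t$ we may assume $\Phi''(0)=1$ and $\Phi^{(4)}(0)=-1$, so that
\begin{equation}\label{e:taylor}
0<\Phi''\le1,\qquad \Phi'''(r)=-r+O(r^2).
\end{equation}
We use two symmetries. The reflection $(r_\alpha,v_\alpha)\mapsto(r_{-\alpha-1},-v_{-\alpha})$ exchanges left- and right-moving waves. The map $u\mapsto-u$ replaces $\Phi$ by $\Phi(-\,\cdot)$, which again satisfies Assumption \ref{a:main}. Unless stated otherwise, $c$ and $C$ are positive constants that depend only on $\Phi$, and $a\asymp b$ means $cb\le a\le Cb$.

\subsection{Conservative shocks and cold Riemann solutions}\label{s:shocks}

A shock of \eqref{e:p} with speed $\si$ and states $u_\pm$ satisfies
\[
v_+-v_-=\si(r_--r_+),\qquad \Phi'(r_-)-\Phi'(r_+)=\si^2(r_--r_+).
\]
It conserves energy precisely when the trapezoidal rule integrates $\Phi'$ exactly between $r_+$ and $r_-$, see \cite[\S2.1]{HR10b}. This means
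\[
\int_0^1x(1-x)\,\Phi'''\big(r_++x(r_--r_+)\big)\dd x=0 .
\]
By \eqref{e:taylor} and the implicit function theorem, for small $r_+$ there is a unique small solution $r_-=r_+^\flat=-r_++O(r_+^2)$. The weak conservative shocks are those with $0<|r_+|\le\eps_0$ and $r_-=r_+^\flat$, together with their reflections. They are supersonic, since
\begin{equation}\label{e:speeds}
\si^2=1-\tfrac16r_+^2+O(|r_+|^3),\qquad \Phi''(r_\pm)=1-\tfrac12r_+^2+O(|r_+|^3).
\end{equation}

A \emph{cold Riemann solution} is determined by a middle state $u_\sM=(r_\sM,v_\sM)$ and two distances $r_\sL,r_\sR$, where $r_\sL r_\sM r_\sR\ne0$. For $i\in\{\sL,\sR\}$ put $\tilde r_i=r_i$ if $r_ir_\sM>0$. Otherwise we require $|r_i|\le\eps_0$ and put $\tilde r_i=r_i^\flat$. We further require that
\begin{equation}\label{e:cold}
|\tilde r_\sL|,\,|\tilde r_\sR|\le|r_\sM|,\qquad \Phi''\text{ takes the value }\Phi''(r_\sM)\text{ on both half-axes.}
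\end{equation}
The last condition always holds if $r_\sM$ is small or $\Phi''$ is even. Set $\la_\sM=\sqrt{\Phi''(r_\sM)}$ and $\la_\sR=\sqrt{\Phi''(\tilde r_\sR)}\ge\la_\sM$. For $\la\in[0,\la_\sM]$ let $\RS(\la)=u_\sM$. For $\la\in[\la_\sM,\la_\sR]$ let $\RS(\la)=(r,v)$ be the rarefaction wave
\[
\Phi''(r)=\la^2,\qquad rr_\sM>0,\qquad v=v_\sM+\int_r^{r_\sM}\sqrt{\Phi''}.
\]
It ends in a state $\tilde u_\sR$ with distance $\tilde r_\sR$, and $\RS$ is continued by this constant. If $\tilde r_\sR=r_\sR$, then $u_\sR=\tilde u_\sR$. Otherwise $\RS$ jumps from $\tilde u_\sR$ to $u_\sR$ across the conservative shock, whose speed is $\si_\sR>\la_\sR$. For $\la<0$ we use the reflected construction with $r_\sL$.

The total velocity jump is
\[
v_\sR-v_\sL=\sum_{i\in\{\sL,\sR\}}\Big(\int_{\tilde r_i}^{r_\sM}\sqrt{\Phi''}+\si_i(\tilde r_i-r_i)\Big),
\]
where $\si_i>0$ and the last term is absent if there is no shock. It is strictly increasing in $r_\sM$ on each of the two admissible ranges. Hence the data with no shock, with one shock, and with two shocks each form a set with non-empty interior.

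\subsection{Reformulation and relative energy}

We interleave velocities and distances by setting
\[
z_{2\alpha}=-v_\alpha,\qquad z_{2\alpha+1}=r_\alpha,\qquad
h_j(z)=\begin{cases}\frac12z^2&\text{for even }j,\\ \Phi(z)&\text{for odd }j,\end{cases}
\]
and place the site $j$ at the position $j/2$. Then \eqref{e:FPU} becomes
\begin{equation}\label{e:z}
\dot z_j=p_{j-1}-p_{j+1},\qquad p_j=h_j'(z_j).
\end{equation}
Constant states such as $u_\pm$ become $2$-periodic sequences $z^\pm$.

For any function $h$ we write $h(z|\bar z)=h(z)-h(\bar z)-h'(\bar z)(z-\bar z)$. For $R$ in a bounded set and all $r\in\R$, the relative energy $\eta=\Phi(r|R)$ satisfies
\begin{equation}\label{e:eta}
\tfrac12\big(\Phi'(r)-\Phi'(R)\big)^2\le\eta\le\tfrac12(r-R)^2,\quad |r-R|\le C(\sqrt\eta+\eta),\quad |\Phi'(r|R)|\le C\eta .
\end{equation}
This follows from $0<\Phi''\le1$ and $\eta\ge c\min\{|r-R|,|r-R|^2\}$.

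Let $z$ solve \eqref{e:z} and let $\bar z_j(t)$ be arbitrary $C^1$-functions. Put $\bar p_j=h_j'(\bar z_j)$ and $q_j=p_j-\bar p_j$, and let $\zeta_j=\dot{\bar z}_j-\bar p_{j-1}+\bar p_{j+1}$ be the residual. Differentiation gives
\begin{equation}\label{e:local}
\ddt h_j(z_j|\bar z_j)=q_{j-1}q_j-q_jq_{j+1}+h_j'(z_j|\bar z_j)\,\dot{\bar z}_j-q_j\zeta_j .
\end{equation}
Both of our weighted estimates will lead to the function
\begin{equation}\label{e:B}
\begin{split}
B(r;R,k)&=\Phi''(R)\,\Phi(r|R)-\tfrac12\big(\Phi'(r)-\Phi'(R)\big)^2-k\,\Phi'(r|R)\\
&=\int_R^r\big(\Phi''(R)-\Phi''(x)\big)\big(\Phi'(x)-\Phi'(R)+k\big)\dd x .
\end{split}
\end{equation}

\begin{lemma}\label{l:B}
Let $\eps>0$ be small and $|R|,|k|\le3\eps$. Then for all $r\in\R$, with $\eta=\Phi(r|R)$,
\[
B(r;R,k)\ge2\eps^2\eta-C\eps^2\min\{\eta,\eps^2\}.
\]
\end{lemma}

\begin{proof}
Let $q(x)=\Phi'(x)-\Phi'(R)$, so that $\eta=\int_R^rq$. If $|x-R|\ge12\eps$, then $|q(x)|\ge6\eps\ge2|k|$ and $\Phi''(R)-\Phi''(x)\ge4\eps^2$, by \eqref{e:taylor} and the monotonicity of $\Phi''$ on each half-axis. There the integrand in \eqref{e:B} has the sign of $q$ and modulus at least $2\eps^2|q|$. If $|x-R|\le12\eps$, its modulus is at most $C\eps^2|q|$. This second range contributes at most $\min\{\eta,72\eps^2\}$ to $\eta$.
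\end{proof}

\subsection{Estimates for weak fronts}

By symmetry we consider $\si>0$ and $r_+=-\eps<0$, with $\eps$ small. Define $g$ and $f_\eps$ on $[0,1]$ by
\[
g(y)=\frac{\Phi'\big(r_++y(r_--r_+)\big)-\Phi'(r_+)}{\Phi'(r_-)-\Phi'(r_+)}=y+\frac{\eps^2}{12}f_\eps(y).
\]
Then $f_\eps(0)=f_\eps(1)=0$, and \eqref{e:taylor} gives $f_\eps\to f$ in $C^2$ as $\eps\to0$, where $f(y)=4y(1-y)(2y-1)$.

We use the following result of \cite[Theorem 1.1, Lemma 2.2, Remarks 2.3 and 3.2]{HR10b}: for a convex potential with convex-concave force, every supersonic conservative shock is realised by a monotone $C^2$-front. In our notation its distance profile is $r_++(r_--r_+)y$, where $y$ decreases from $1$ to $0$ and solves
\begin{equation}\label{e:front}
y=\Lambda*g(y),\qquad \Lambda(x)=\max\{1-|x|,0\}.
\end{equation}
We fix any such front and translate it so that $y(0)=\frac12$. Let $Z(s)$ be the corresponding solution of \eqref{e:z} at time $s$, and set
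\[
d_j=h_j'(z_j^-)-h_j'(z_j^+),\qquad Y_j(s)=\frac{h_j'(Z_j(s))-h_j'(z_j^+)}{d_j},\qquad x_j=\frac j2-\si s .
\]
Here $d_j=2\eps+O(\eps^2)$ depends only on the parity of $j$. The normalised forces and velocities are
\begin{equation}\label{e:Yj}
Y_j=g(y(x_j))\quad\text{for odd }j,\qquad Y_j=\int_{x_j-1/2}^{x_j+1/2}g(y(x))\dd x\quad\text{for even }j .
\end{equation}
We also put
\[
m_j=Y_j-Y_{j+1},\qquad n_j=m_{j-1}+m_j,\qquad \xi_j=\eps x_j,\qquad Y(\xi)=\frac1{1+e^{2\xi}} .
\]
Note that $\sum m_j=1$ and $Y'=-2Y(1-Y)$, and that \eqref{e:z} reads $\partial_sZ_j=d_{j+1}n_j$. The convergence of small fronts to the kink is known, see \cite{Ioo00,NW23}. We include a proof because we need a bound that is uniform in the tails.

\begin{lemma}\label{l:front}
For small $\eps$ and all $j$ and $s$ we have $0<Y_j<1$ and
\begin{equation}\label{e:m}
m_j\ge c\,\eps\,Y_j(1-Y_{j+1}),\qquad Y_{j+1}\ge cY_j .
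\end{equation}
As $\eps\to0$, we have $Y_j-Y(\xi_j)\to0$ and $\frac2\eps m_j-|Y'(\xi_j)|\to0$, uniformly for bounded $\xi_j$.
\end{lemma}

\begin{proof}
\begin{enumerate}
\item The function $\psi=-y'\ge0$ is bounded and solves $\psi=\Lambda*(g'(y)\psi)$, with $\frac12\le g'\le2$. For $|x-x'|\le2$ this gives the Harnack inequality
\[
\psi(x)\le2\int_{x'-3}^{x'+3}\psi\le C(\Lambda*\Lambda*\Lambda*\Lambda*\psi)(x')\le C\psi(x').
\]
In particular $\psi>0$. For odd $j$, \eqref{e:Yj} shows that $m_j$ and $m_{j-1}$ are the two integrals
\begin{equation}\label{e:mint}
\int_0^1(1-x)\,\big(g'(y)\psi\big)(x_j\pm x)\dd x .
\end{equation}
Hence $m_j\asymp\psi(x_j)$ for all $j$. Summing $m_{i+1}\ge cm_i$ over $i\ge j$ gives $Y_{j+1}\ge cY_j$.

\item We have $\hat\Lambda(k)=(2-2\cos k)/k^2$. The function $\hat\Gamma=k^2\hat\Lambda/(12(1-\hat\Lambda))$ is bounded with bounded derivative, and $\hat\Gamma(0)=1$. It satisfies $\hat\Gamma=\frac16(1-\cos k)+\hat\Lambda\hat\Gamma$, and the last term lies in $H^1$. So $\Gamma$ is a finite signed measure of mass one with $\Gamma-\Lambda*\Gamma=-\frac1{12}\Lambda''$.

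By \eqref{e:front}, the continuous function $T=y''+\eps^2\,\Gamma*f_\eps(y)$ vanishes at infinity and satisfies $T=\Lambda*T$. It can have neither a positive maximum nor a negative minimum, so $T=0$. Therefore the functions $y(\cdot/\eps)$ are bounded in $C^2$. Each of their limit points in $C^1_{\rm loc}$ is a nonincreasing solution of $y''=-f(y)$ with values in $[0,1]$ and $y(0)=\frac12$. The only such solutions are $Y$ and the constant $\frac12$.

\item Suppose the constant occurs. Since $f'(\frac12)=2$, we then have $g'(y)\ge1+\eps^2/8$ on $|x|\le2/\eps$ along a sequence $\eps\to0$. Take the largest $a>0$ with $\psi\ge a\cos(\eps x)$ on this interval. A contact point satisfies $|x|<\pi/(2\eps)$, and there
\[
\psi(x)\ge(1+\eps^2/8)\,\hat\Lambda(\eps)\,a\cos(\eps x)>a\cos(\eps x),
\]
because $\hat\Lambda(\eps)\ge1-\eps^2/12$. This is a contradiction. Thus $y(\cdot/\eps)\to Y$ in $C^1_{\rm loc}$. With \eqref{e:Yj} and \eqref{e:mint} we obtain the convergence statements, and also \eqref{e:m} for bounded $\xi_j$.

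\item Since $f'(0)=f'(1)=-4$, there is $L$ such that $g'(y)\le1-\eps^2/4$ for $|x|\ge L/\eps$. Let $x'\ge L/\eps+1$ and $\bar\psi(x)=e^{-\eps(x-x')}\max_{[x'-1,x']}\psi$. On $[x',\infty)$ we have $\Lambda*(g'(y)\bar\psi)\le\bar\psi$, and on $[x'-1,x']$ we have $\psi\le\bar\psi$. So $S=\sup_{x\ge x'}(\psi-\bar\psi)_+$ satisfies $S\le(1-\eps^2/4)S$, that is, $S=0$. Integration and the Harnack inequality give $y(x')\le C\psi(x')/\eps$. In the same way $1-y\le C\psi/\eps$ in the left tail. Since $m_j\asymp\psi(x_j)$, this proves \eqref{e:m} in both tails.\qedhere
\end{enumerate}
\end{proof}

Let $\gamma_j=1/Y_j-1$. By \eqref{e:m} we have $\gamma_{j+1}-\gamma_j\ge c\eps\gamma_{j+1}$. Moreover, $\gamma_j$ decreases in $s$, and $\gamma_j(s+1/\si)=\gamma_{j-2}(s)$. Hence, with $\kappa=c\eps$,
\begin{equation}\label{e:gamma}
\gamma_{j+1}\ge e^\kappa\gamma_j,\qquad \gamma_j\asymp1\ \text{ for }|\xi_j|\le1,\qquad \gamma_j(s')\le Ce^{-\kappa(s'-s)}\gamma_j(s)\ \text{ for }s'\ge s .
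\end{equation}
In particular the front approaches its limits exponentially.

\section{Proof of global stability and of the speed limit}\label{s:main}

\subsection{The weighted relative energy}

Given a state $z$, a phase $s$ and a parameter $\delta\in[0,\frac14]$, we introduce the weights
\[
a_j=\frac1{Y_j(s)+\delta}.
\]
We write $\eta_j=h_j(z_j|Z_j(s))$ and $q_j=h_j'(z_j)-h_j'(Z_j(s))$, and use the scaled quantities
\[
w_j=\frac{q_j}{d_j},\qquad \theta_j=a_jw_j,\qquad e_j=\frac{a_j^2}{d_j^2}\,\eta_j,\qquad
B_j=\frac{a_j^2}{\eps^2d_j^2}\,B\Big(z_j;Z_j,\frac{d_j}{a_j}\Big),
\]
the last one for odd $j$ only. By \eqref{e:eta},
\begin{equation}\label{e:basic}
\theta_j^2\le2e_j,\qquad \frac{a_j}{d_j}|z_j-Z_j|\le C(\sqrt{e_j}+\eps e_j),\qquad \eps^2|B_j|\le Ce_j .
\end{equation}
Our functionals are
\begin{align*}
\cQ&=\sum_jn_je_j, & \cG&=\sum_jn_j\,h_j''(Z_j)\Big(e_j+\frac{a_j}{d_j}(z_j-Z_j)\Big),\\
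\cK&=\frac1{2\eps^2}\sum_jm_j(\theta_{j+1}-\theta_j)^2, & \cD&=\cK+\sum_{j\text{ odd}}n_jB_j .
\end{align*}
If $\cQ<\infty$, then all these sums converge absolutely by \eqref{e:basic}, and for small $\eps$
\begin{equation}\label{e:Glow}
\cG\ge\tfrac12\cQ-C\sqrt{\cQ}\ge-C .
\end{equation}

\begin{lemma}\label{l:identity}
Let $z$ solve \eqref{e:z}, let $s=s(t)$ be $C^1$, and put $\omega=d_0d_1$. Then
\[
\ddt(a_j\eta_j)=a_jq_{j-1}q_j-a_{j+1}q_jq_{j+1}+\pi_j ,
\]
where, whenever $\cQ<\infty$, the series $\sum_j\pi_j$ converges absolutely to $-\omega\big(\eps^2\cD+(\dot s-1)\cG\big)$.
\end{lemma}

\begin{proof}
For $\dot s=1$ we can apply \eqref{e:local} with $\zeta=0$. In general the chain rule adds one term, so that
\[
\pi_j=(a_{j+1}-a_j)q_jq_{j+1}+\eta_j\,\partial_sa_j+a_jh_j'(z_j|Z_j)\,\partial_sZ_j+(\dot s-1)\,\partial_s(a_j\eta_j).
\]
We have
\[
\partial_sZ_j=\frac{\omega n_j}{d_j},\qquad \partial_sa_j=-\omega n_j\frac{a_j^2}{d_j^2}h_j''(Z_j),\qquad \partial_s\eta_j=-h_j''(Z_j)(z_j-Z_j)\,\partial_sZ_j ,
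\]
and hence $\sum\partial_s(a_j\eta_j)=-\omega\cG$. Next, $a_{j+1}-a_j=a_ja_{j+1}m_j$ gives
\[
\sum_j(a_{j+1}-a_j)q_jq_{j+1}=\omega\sum_jm_j\theta_j\theta_{j+1}=\frac\omega2\sum_jn_j\theta_j^2-\omega\eps^2\cK .
\]
The remaining terms at site $j$ add up to
\[
-\omega n_j\frac{a_j^2}{d_j^2}\Big(h_j''(Z_j)\eta_j-\tfrac12q_j^2-\frac{d_j}{a_j}h_j'(z_j|Z_j)\Big).
\]
This vanishes for even $j$, and equals $-\omega\eps^2n_jB_j$ for odd $j$.
\end{proof}

\subsection{The limit functional}

Let $\mu$ be the probability measure $\dd\mu=|Y'|\dd\xi=2Y(1-Y)\dd\xi$, and let
\[
\beta(Y,w)=Y(2Y-1)+\tfrac23(3Y-1)\,w+\tfrac12w^2 .
\]
For $Y\in[0,1]$ we have $\beta\ge\frac14w^2-C$. So for $\rho\ge0$ and $\vt\in H^1_{\rm loc}\cap L^2(\mu)$ the integral
\[
I_\rho(\vt)=\int_\R\Big(\tfrac18\vt'^2+\beta(Y,\rho Y\vt)\,\vt^2\Big)\dd\mu
\]
is well defined in $(-\infty,\infty]$.

\begin{lemma}\label{l:limit}
We have $I_\rho(\vt)\ge0$. If $I_\rho(\vt)=0$ and $\int(2\vt+\rho\vt^2)\dd\mu=0$, then $\vt=0$.
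\end{lemma}

\begin{proof}
Put $J=Y^2(1-Y)(\frac12\vt^2+\frac\rho3\vt^3)$. Expanding and using $Y'=-2Y(1-Y)$ we find
\[
\Big(\tfrac18\vt'^2+\beta(Y,\rho Y\vt)\vt^2\Big)|Y'|=\tfrac18\big(\vt'-2Y\vt(1+\rho\vt)\big)^2|Y'|+J' .
\]
Suppose $I_\rho(\vt)<\infty$. Then $\rho Y\vt^2\in L^2(\mu)$, so $J\in L^1(\R)$, and $J$ tends to zero along suitable sequences $\xi\to\pm\infty$. Hence $I_\rho(\vt)\ge0$, with equality only if $\vt'=2Y\vt(1+\rho\vt)$ on $\R$.

A nontrivial solution of this equation has no zero. The integral constraint then forces $\rho\vt(\xi_0)=-2$ at some point $\xi_0$. The function $\theta=\rho\vt$ satisfies $\theta'\ge Y\theta^2$ wherever $\theta\le-2$. Thus $\theta\le-2$ and $\theta'\ge Y(\xi_0)\theta^2$ for all $\xi\le\xi_0$. So $\theta$ blows up at a finite point to the left of $\xi_0$, which is impossible.
\end{proof}

\subsection{Coercivity for states of arbitrary size}

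The next estimate is the core of the paper. Its hypothesis on $w_j$ is void for $\delta=0$.

\begin{theorem}\label{t:key}
There is $M\ge4$ with the following property. Let $0<\eps\le1/M$, $\ 0\le\delta\le1/M$ and $s\in\R$. Let $z$ be any state such that $\cQ<\infty$ and $|w_j|\le1/M$ whenever $Y_j<\delta$. Then
\[
\cD+M\cG^2\ge\cQ/M .
\]
\end{theorem}

\begin{proof}
Otherwise there are a sequence $M\to\infty$ and admissible $\eps,\delta,s,z$ with
\begin{equation}\label{e:contra}
\cD+M\cG^2<\rho^2/M,\qquad \rho:=\sqrt{\cQ}>0 .
\end{equation}
We suppress the sequence index, and $o(1)$ refers to this sequence.
\begin{enumerate}
\item \emph{Pointwise bounds.} For even $j$ we have $z_j-Z_j=d_jw_j$ and $e_j=\frac12\theta_j^2$. Let $j$ be odd. Since $\eta_j\ge\frac12d_j^2w_j^2$, Lemma \ref{l:B} provides a constant $K$ such that
\begin{equation}\label{e:large}
B_j\ge-Ce_j\ \text{ always},\qquad B_j\ge e_j\ \text{ if }|w_j|\ge K .
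\end{equation}
If $w_j$ lies in a fixed bounded set, then $z_j-Z_j=(1+o(1))d_jw_j$. Moreover, $Z_j=\eps(2Y_j-1+o(1))$. Substituting $x=Z_j+2\eps x'$ in \eqref{e:B} and using \eqref{e:taylor}, we get
\[
a_j^{-2}B_j=\int_0^{w_j}2x'(2Y_j-1+x')(x'+Y_j)\dd x'+o(1)w_j^2 .
\]
Hence, uniformly in $j$ for bounded $w_j$,
\begin{equation}\label{e:small}
e_j=\big(\tfrac12+o(1)\big)\theta_j^2,\qquad B_j=\big(\beta(Y_j,w_j)+o(1)\big)\theta_j^2 .
\end{equation}

\item \emph{Compactness.} By \eqref{e:contra} and \eqref{e:large} we have $\cK+M\cG^2\le C\rho^2$. Thus $\cG/\rho\to0$, and \eqref{e:Glow} shows that $\rho$ is bounded. Consider the piecewise linear function with values $\theta_j/\rho$ at the points $\xi_j$, whose spacing is $\eps/2$. By Lemma \ref{l:front} and the bounds on $\cK$ and $\sum n_j\theta_j^2$, these functions are bounded in $H^1_{\rm loc}$. Along a subsequence, $\rho\to\rho_*\ge0$ and they converge to some $\vt$, weakly in $H^1_{\rm loc}$ and locally uniformly.

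For bounded $\xi_j$ we have $w_j-(\rho_*Y\vt)(\xi_j)\to0$, so \eqref{e:small} applies there. In particular, for every $L$,
\begin{equation}\label{e:Qloc}
\rho^{-2}\sum_{|\xi_j|\le L}n_je_j\to\int_{-L}^L\vt^2\dd\mu ,
\end{equation}
and therefore $\vt\in L^2(\mu)$.

\item \emph{The tails.} Let $L$ be large. For $\xi_j<-L$ the value $Y_j$ is close to $1$, and
\[
\beta(1,w)=1+\tfrac43w+\tfrac12w^2\ge\tfrac19 .
\]
So \eqref{e:large} and \eqref{e:small} give $B_j\ge\frac15e_j$ for all odd $j$ with $\xi_j<-L$, far enough along the sequence.

For the right tail let $j_0$ be the first site with $\xi_{j_0}\ge0$. Then $|\theta_{j_0}|\le C$, and \eqref{e:m} gives $m_i\ge c\eps Y_i$ for $i\ge j_0$. In particular $Y_{i+1}\le(1-c\eps)Y_i$. For $j>j_0$ we obtain
\[
(\theta_j-\theta_{j_0})^2\le2\eps^2\cK\sum_{j_0\le i<j}\frac1{m_i}\le C\eps\sum_{j_0\le i<j}\frac1{Y_i}\le\frac C{Y_j}.
\]
Hence $|w_j|\le2Y_j|\theta_j|\le C\sqrt{Y_j}$ if $Y_j\ge\delta$, while $|w_j|\le1/M$ if $Y_j<\delta$. For $\xi_j>L$ we conclude that $Y_j+|w_j|\le Ce^{-L}+o(1)$. By \eqref{e:small}, for odd $j$ in this range,
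\[
e_j\le\theta_j^2,\qquad B_j\ge-\big(Ce^{-L}+o(1)\big)e_j .
\]

\item \emph{Passage to the limit.} Let $\cK_L$ be the part of $\cK$ in which both $\xi_j$ and $\xi_{j+1}$ lie outside $[-L,L]$, and put
\[
T_L=\limsup\ \rho^{-2}\Big(\cK_L+\tfrac15\sum_{j\text{ odd},\ \xi_j<-L}n_je_j\Big)\ge0 .
\]
Divide \eqref{e:contra} by $\rho^2$. Step 3, Lemma \ref{l:front}, \eqref{e:small} and weak lower semicontinuity give
\[
\int_{-L}^L\Big(\tfrac18\vt'^2+\beta(Y,\rho_*Y\vt)\vt^2\Big)\dd\mu+T_L\le Ce^{-L}.
\]
Letting $L\to\infty$ and using $I_{\rho_*}(\vt)\ge0$, we find $I_{\rho_*}(\vt)=0$ and $T_L\to0$.

\item \emph{No loss at infinity.} Let $l$ be the first site with $\xi_l>L$, and put $\phi_j=\theta_j-\theta_l$. Since $\sum_{j>i}n_j=Y_i+Y_{i+1}\le Cm_i/\eps$ for $i\ge l$, we have
\[
\sum_{j>l}n_j\phi_j^2\le\frac C\eps\sum_{i\ge l}m_i\,|\phi_{i+1}-\phi_i|\,\big(|\phi_i|+|\phi_{i+1}|\big)\le C\,\cK_L^{1/2}\Big(\sum_{j>l}n_j\phi_j^2\Big)^{1/2}.
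\]
The left-hand side is finite, and hence at most $C\cK_L$. The same Hardy inequality holds in the left tail, where $\sum_{j\le i}n_j\le2(1-Y_{i+1})\le Cm_i/\eps$. This controls $\sum n_j\theta_j^2$ in both tails. It therefore controls $\sum n_je_j$ there, except for the odd sites on the left, and those are part of $T_L$. Altogether,
\[
\limsup\ \rho^{-2}\sum_{|\xi_j|>L}n_je_j\le Ce^{-2L}\big(\vt(L)^2+\vt(-L)^2\big)+CT_L .
\]
As $\vt\in L^2(\mu)$, the right-hand side tends to zero along a sequence $L\to\infty$. With \eqref{e:Qloc} we get $\int\vt^2\dd\mu=1$. By \eqref{e:basic} the tails of $\cG/\rho$ are small as well, so that
\[
0=\lim\cG/\rho=\int(\rho_*\vt^2+2\vt)\dd\mu .
\]
This contradicts Lemma \ref{l:limit}.\qedhere
\end{enumerate}
\end{proof}

We fix this $M$ and choose $\eps_0\le1/M$ so small that all statements for small $\eps$ apply, both to $\Phi$ and to $\Phi(-\,\cdot)$. For a solution $z$ we define the phase by
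\begin{equation}\label{e:shift}
\dot s=1+2M\eps^2\,\cG(z(t),s),\qquad s(0)=0 .
\end{equation}
In both applications below, $\sup_je_j$ is locally bounded in $(t,s)$. The series for $\cG$ and $\sum\pi_j$ then converge locally uniformly. In particular $\cG$ is continuous, and \eqref{e:shift} has a maximal $C^1$-solution by Peano's theorem. Whenever Theorem \ref{t:key} applies, Lemma \ref{l:identity} gives
\begin{equation}\label{e:diss}
\sum_j\pi_j\le-\omega\eps^2\big(\cQ/M+M\cG^2\big).
\end{equation}
To pass from integrated to pointwise convergence we use the following observation.

\begin{lemma}\label{l:barbalat}
Suppose that $\cQ\in L^1(0,\infty)$ and $\dot s-1\in L^2(0,\infty)$. Suppose also that, for every $L$, the values $z_j(t)$ with $|j/2-\si s(t)|\le L$ are bounded uniformly in $t\geq0$. Then for every $L$
\[
\max_{|j/2-\si s(t)|\le L}|z_j(t)-Z_j(s(t))|\to0\qquad\text{as }t\to\infty .
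\]
\end{lemma}

\begin{proof}
The function $s$ is uniformly continuous, and by \eqref{e:z} the derivatives $\dot z_j$ are bounded in each window. So a deviation of fixed size at a site of the window persists, with half that size, for a fixed time. During this time $\cQ$ is bounded below by a positive constant. As $\cQ$ is integrable, this cannot happen at arbitrarily late times.
\end{proof}

\subsection{Perturbations of finite energy}

\begin{proof}[Proof of Theorem \ref{t:main}, part 1]
The affine space $Z(0)+\ell^2$ is invariant under the flow and contains all $Z(s)$. For $\delta>0$ let $\cE_\delta=\sum_ja_j\eta_j$. By dominated convergence,
\begin{equation}\label{e:dom}
\delta\,\cE_\delta(0)=\sum_j\frac{\delta}{Y_j+\delta}\,\eta_j\Big|_{t=0}\to0\qquad\text{as }\delta\to0 .
\end{equation}
Choose $\delta\le1/M$ such that $4\delta\cE_\delta(0)<\min_jd_j^2/M^2$. At all times
\begin{equation}\label{e:ahead}
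\sum_{Y_j<\delta}\tfrac12d_j^2w_j^2\le\sum_{Y_j<\delta}\eta_j\le2\delta\cE_\delta .
\end{equation}
So Theorem \ref{t:key} applies as long as $4\delta\cE_\delta(t)\le\min_jd_j^2/M^2$, and during that time $\cE_\delta$ does not increase, by \eqref{e:diss}. The condition therefore persists, and
\[
\cE_\delta(t)+\omega\eps^2\int_0^t\big(\cQ/M+M\cG^2\big)\dd t'\le\cE_\delta(0).
\]
It follows that $\dot s-1\in L^2$, so $s$ is global, and that $\cQ\in L^1$. Since $a_j\ge\frac12$, \eqref{e:eta} shows that $z(t)-Z(s(t))$ is bounded in $\ell^2$. Lemma \ref{l:barbalat} gives convergence in each bounded window around $X(t)=\si s(t)$. This also implies $\cG\to0$, that is, $\dot X\to\si$.

It remains to control the region far ahead. Repeat the construction with a much smaller parameter $\delta'$, and call the phase $s'$. Then $Z(s)-Z(s')$ is bounded in $\ell^2$, so $s-s'$ is bounded. For large $L$, all sites with $j/2\ge X(t)+L$ thus satisfy $Y_j(s')<\delta'$, and both fronts are uniformly $\ell^2$-close to $z^+$ there. Now \eqref{e:ahead} and \eqref{e:dom}, applied to $\delta'\to0$, give
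\[
\lim_{L\to\infty}\ \sup_{t\ge0}\sum_{j/2\ge X(t)+L}|z_j(t)-Z_j(s(t))|^2=0 .\qedhere
\]
\end{proof}

\subsection{The speed limit}

We prove part 2 of Theorem \ref{t:main} in a quantitative form, with $\kappa=c\eps$ as in \eqref{e:gamma}.

\begin{theorem}\label{t:speed}
Let $z(0)$ be bounded with $z_j(0)=z_j^+$ for $j\ge0$, and put $N=\sum_{j<0}e^{\kappa j}|z_j(0)-z_j^+|^2$. There is $t_*$ with $0\le t_*\le C(N+\eps)/\eps^2$ such that
\begin{equation}\label{e:speed}
\sum_{j\ge2\si(t+t_*)}e^{\kappa(j-2\si(t+t_*))}\,|z_j(t)-z_j^+|^2\le C\eps\qquad\text{for all }t\ge0 .
\end{equation}
Moreover, either $z(t)-z^+$ or, for some $s_\infty\in\R$, the difference $z(t)-Z(t+s_\infty)$ tends to zero in $\ell^2(\{j/2\ge\si t-L\})$ for every $L$.
\end{theorem}

\begin{proof}
We take $\delta=0$, so that $a_j=1+\gamma_j$.
\begin{enumerate}
\item \emph{A Lyapunov function.} For every $\lambda>0$, the equation for $z-z^+$ is globally Lipschitz in $\ell^\infty$ with weight $1+e^{\lambda j}$. So $z_j-z_j^+$ decays faster than any exponential as $j\to\infty$, locally uniformly in $t$. By \eqref{e:m} the weights $a_j$ grow at most exponentially, and $|Z_j-z_j^+|\le C\eps Y_j$. Hence $\sup_je_j$ is locally bounded in $(t,s)$.

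The sum $\sum a_j\eta_j$ may diverge at $-\infty$. However, $a_j\big(h_j'(Z_j)-h_j'(z_j^+)\big)=d_j$ implies
\begin{equation}\label{e:split}
a_j\eta_j=\gamma_j\big(h_j(z_j|z_j^+)-h_j(Z_j|z_j^+)\big)+h_j(z_j|z_j^-)-h_j(Z_j|z_j^-).
\end{equation}
We therefore define
\[
\cN=\sum_j\gamma_j\big(h_j(z_j|z_j^+)-h_j(Z_j|z_j^+)\big),\qquad \cF=\cN+\omega(s-t).
\]
Differentiate \eqref{e:split} in time, using Lemma \ref{l:identity} on the left and \eqref{e:local} for the last two terms, and sum over a large interval. At the left end the fluxes of $a_j\eta_j$ and $h_j(z_j|z_j^-)$ differ by a term that tends to zero, and the flux of $h_j(Z_j|z_j^-)$ tends to zero. At the right end these three fluxes tend to $0$, $\omega$ and $\omega\dot s$. This gives $\sum\pi_j=\dot\cN-\omega+\omega\dot s=\dot\cF$, and \eqref{e:diss} becomes
\begin{equation}\label{e:Fdot}
\dot\cF\le-\omega\eps^2\big(\cQ/M+M\cG^2\big).
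\end{equation}

\item \emph{The bound \eqref{e:speed}.} By \eqref{e:gamma} we have $\cF(0)\le CN$. By \eqref{e:m},
\[
\sum_j\gamma_jh_j(Z_j|z_j^+)\le C\eps^2\sum_jY_j(1-Y_j)\le C\eps .
\]
With $t_*=C(N+\eps)/\omega$, the monotonicity of $\cF$ yields
\begin{equation}\label{e:barrier}
0\le\sum_j\gamma_j(s(t))\,h_j(z_j(t)|z_j^+)\le\omega\big(t+t_*-s(t)\big).
\end{equation}
Thus $s\le t+t_*$. Since $\dot s$ is bounded below by \eqref{e:Glow}, the phase is global. The last inequality in \eqref{e:gamma} now gives
\[
\sum_j\gamma_j(t+t_*)\,h_j(z_j(t)|z_j^+)\le C\omega\sup_{x\ge0}xe^{-\kappa x}\le C\eps ,
\]
and \eqref{e:speed} follows from \eqref{e:gamma} and \eqref{e:eta}.

\item \emph{The two alternatives.} If $\cF\to-\infty$, then $t-s\to\infty$, because $\cN\geq-C\eps$. By \eqref{e:barrier} and \eqref{e:gamma} we get $\sum\gamma_j(t)h_j(z_j|z_j^+)\to0$. This is the first alternative.

Otherwise $\cF$ has a finite limit $\omega s_\infty$, and \eqref{e:Fdot} shows $\cQ\in L^1$ and $\dot s-1\in L^2$. The $j$-th term of $\cN$ equals $\gamma_j(\eta_j+d_jY_j(z_j-Z_j))$, and $\gamma_j=a_j^2Y_j(1-Y_j)\le Ca_j^2n_j/\eps$. So \eqref{e:basic} gives $|\cN|\le C(\cQ+\sqrt{\cQ})$. Choose $t_n\in[n,n+1]$ with $\cQ(t_n)\to0$. Then $s(t_n)-t_n\to s_\infty$, and $\dot s-1\in L^2$ implies $s(t)-t\to s_\infty$.

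The sum in \eqref{e:barrier} is therefore bounded. This provides the local bounds needed in Lemma \ref{l:barbalat}, as well as uniform exponential decay ahead of the front. The second alternative follows.\qedhere
\end{enumerate}
\end{proof}

\section{The Riemann problem and nucleation of fronts}\label{s:riemann}

Let $\RS$ be a cold Riemann solution and put $\nu=|r_\sM|$. By \eqref{e:cold} there is $A\ge1$ with
\begin{equation}\label{e:A}
\Phi''(\pm A)\le\Phi''(r_\sM),\qquad \nu\le A\min\{|r_\sL|,|r_\sR|\}.
\end{equation}
In this section constants may also depend on $A$. Note that $\nu\le A$, and that each shock of $\RS$ has amplitude $\eps\asymp\nu$. We write $\eta(u|\bar u)=\frac12(v-\bar v)^2+\Phi(r|\bar r)$. In view of \eqref{e:eta}, the following result contains part 3 of Theorem \ref{t:main}.

\begin{theorem}\label{t:riemann}
Suppose that $u(0)$ differs from the step data of $\RS$ only for $|\alpha|\le L$, and let $E$ be the squared $\ell^2$-norm of the difference. Then
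\begin{equation}\label{e:riemann}
\sup_{t>0}\ \sum_\alpha\eta\big(u_\alpha(t)\,\big|\,\RS(\alpha/t)\big)\le CE_*,\qquad E_*:=\nu+\nu^2L+E .
\end{equation}
At each shock of $\RS$ the second alternative of Theorem \ref{t:speed} holds.
\end{theorem}

By symmetry we assume $r_\sM=\nu>0$. We describe all constructions for $x\ge0$; those for $x\le0$ are obtained by reflection.

\subsection{A weight for rarefaction waves}

The usual relative energy estimate for rarefaction waves needs $\Phi'(r|\bar r)$ to have a sign. This fails when $r$ lies far beyond the turning point, and we have no pointwise bound that excludes such values. A weight removes the difficulty.

For $\la\in[\la_\sM,\la_\sR]$ let $\cR_-(\la)<0<\cR_+(\la)$ be the two solutions of $\Phi''=\la^2$. The rarefaction wave is $(\cR_+,\cV)$, with $\cV'=-\la\cR_+'$. Define $k$ and $\cB$ by
\begin{equation}\label{e:weight}
k=\Phi'(\cR_+)-\Phi'(\cR_-),\qquad \frac{\cB'}{\cB}=-\frac{\la^2\cR_+'}{k}>0,\qquad \cB(\la_\sM)=1 .
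\end{equation}
For this choice of $k$ and every $r\in\R$ we have
\begin{equation}\label{e:Bpos}
B(r;\cR_+,k)=\int_{\cR_+}^r\big(\la^2-\Phi''(x)\big)\big(\Phi'(x)-\Phi'(\cR_-)\big)\dd x\ge0 .
\end{equation}
Indeed, both factors change sign at $\cR_-$, so the integrand has the sign of $x-\cR_+$.

On $[-A,A]$ we have $1-\Phi''(r)\asymp r^2$ and $|\Phi'''(r)|\asymp|r|$. Hence $|\cR_\pm|\asymp k\asymp\nu$, $\ \la_\sM\ge c$, and $\la_\sR-\la_\sM\le C\nu^2$. Implicit differentiation shows that each of the functions $\Psi=\cR_\pm/\nu$, $\cV/\nu$, $\Phi'(\cR_\pm)/\nu$, $\cB$ satisfies
\begin{equation}\label{e:tame}
|\Psi^{(n)}|\le C\nu^{-2n}\qquad\text{for }n=1,2,3,
\end{equation}
and that $1\le\cB\le C$.

As is customary for viscous rarefaction waves \cite{MN86}, we build a smooth reference from Burgers' equation. Here the corners must widen in time, to make the lattice errors integrable. Let $\Pi$ be the projection of $\R$ onto $[\la_\sM,\la_\sR]$, and let $\chi\ge0$ be a smooth even mollifier supported in $[-1,1]$. Put $\tau=1+\nu^3t$, $\ \varrho=\sqrt\tau/\nu$, and
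\[
\la^0(x,t)=\Pi\Big(\la_\sM+\frac{x-x_0-\la_\sM t}{t+\nu^{-3}}\Big),\qquad \la(x,t)=\int\la^0(x-\varrho x',t)\,\chi(x')\dd x' .
\]
We choose $x_0=C/\nu$ so large that $\la=\la_\sM$ for $x\le2$ and all $t\ge0$. The function $\la$ is non-constant only on an interval of length at most $C\tau/\nu$, which we call the fan. It lies in $x\le\la_\sR t+C\sqrt\tau/\nu$, and $0\le\la_x\le\nu^3/\tau$.

At distance more than $\varrho$ from the two corners of $\la^0$ we have $\la=\la^0$, and thus $\la_t+\la\la_x=0=\la_{xx}$. Near the corners we use
\[
\la_t+\la\la_x=\int\big(\la(x,t)-\la^0(x-\varrho x',t)-\dot\varrho x'\big)\,\la^0_x(x-\varrho x',t)\,\chi(x')\dd x'
\]
and find
\[
|\la_t+\la\la_x|\le C\nu^5\tau^{-3/2},\qquad |\la_{xx}|\le C\nu^4\tau^{-3/2},\qquad |\la_{xxx}|\le C\nu^5\tau^{-2}.
\]
For $\Psi$ as in \eqref{e:tame}, the function $\psi=\Psi(\la(x,t))$ therefore satisfies $|\psi_x|\le C\nu/\tau$ and
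\begin{equation}\label{e:psi}
|\psi_t+\la\psi_x|+|\psi_{xxx}|\le\begin{cases}C\nu^3\tau^{-3/2}&\text{within distance $\varrho$ of a corner},\\ C\nu^3\tau^{-3}&\text{in the rest of the fan}.\end{cases}
\end{equation}

With $\la_j=\la(j/2,t)$ we define $b_j=\cB(\la_j)$, as well as $\bar z_j=\cR_+(\la_j)$ for odd $j$ and $\bar z_j=-\cV(\la_j)$ for even $j$. The two halves of the chain match, since $b=1$ and $\bar z$ is the middle state near $x=0$. From now on $\eta_j=h_j(z_j|\bar z_j)$, and $q_j,\zeta_j$ are as in \eqref{e:local}. That identity gives
\begin{gather}
\ddt(b_j\eta_j)=b_jq_{j-1}q_j-b_{j+1}q_jq_{j+1}+\bar\pi_j,\label{e:blocal}\\
\bar\pi_j=\dot b_j\eta_j+(b_{j+1}-b_j)q_jq_{j+1}+b_jh_j'(z_j|\bar z_j)\dot{\bar z}_j-b_jq_j\zeta_j .\notag
\end{gather}

\begin{lemma}\label{l:rare}
Let $H$ be the sum of $\eta_j$ over all sites within distance $1$ of the two fans. Then
\[
\sum_j\bar\pi_j\le C\nu^3\tau^{-5/4}(H+\nu).
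\]
\end{lemma}

\begin{proof}
Only the sites counted in $H$ contribute, and it suffices to treat the right fan. We have $\cV'=-\la\cR_+'$ and $\Phi'(\cR_+)'=-\la\cV'$. The error of a centred difference is bounded by third derivatives. So \eqref{e:psi} gives
\[
\sum_j\zeta_j^2\le C\nu^8\Big(\tau^{-3}\,\frac{\sqrt\tau}\nu+\tau^{-6}\,\frac\tau\nu\Big)\le C\nu^7\tau^{-5/2}.
\]
Hence $\sum|b_jq_j\zeta_j|\le C\nu^{7/2}\tau^{-5/4}\sqrt H\le C\nu^3\tau^{-5/4}(H+\nu)$.

Each product $q_jq_{j+1}$ involves an even site $i$ and an odd site $i'$, and has the coefficient $b_{j+1}-b_j\ge0$. We bound it by $\frac12\la_iq_i^2+\frac12q_{i'}^2/\la_i$. Let $b_x$ and $\bar r_x$ denote the $x$-derivatives of $\cB(\la)$ and $\cR_+(\la)$ at $x=j/2$. We then replace
\[
\dot b_j\ \text{ by }-\la_jb_x,\qquad \dot{\bar z}_j\ \text{ by }-\la_j\bar r_x\ \ (j\text{ odd}),\qquad \la_i^{-1}\ \text{ by }\la_{i'}^{-1},\qquad b_{j+1}-b_{j-1}\ \text{ by }b_x .
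\]
By \eqref{e:psi}, the bounds on $\la_x$ and $b_x$, and \eqref{e:eta}, the total error is at most $C\nu^3\tau^{-3/2}H$.

At an even site the remaining terms are $\la_jb_x(\frac12q_j^2-\eta_j)=0$. At an odd site we use $\la_j^2b_j\bar r_x=-kb_x$ from \eqref{e:weight} and obtain
\[
-\la_jb_x\eta_j+\frac{b_x}{2\la_j}q_j^2-\la_jb_j\bar r_x\,\Phi'(z_j|\bar z_j)=-\frac{b_x}{\la_j}\,B\big(z_j;\cR_+(\la_j),k(\la_j)\big).
\]
This is nonpositive by \eqref{e:Bpos}.
\end{proof}

\subsection{Convergence to the Riemann solution}

\begin{proof}[Proof of Theorem \ref{t:riemann}]
Let $x_1=C_1E_*/\nu^2$ with a large constant $C_1$, and put
\[
\cH(t)=\sum_{j\in W(t)}b_j\eta_j,\qquad W(t)=\{j:\ -\si_\sL t-x_1\le j/2\le\si_\sR t+x_1\}.
\]
On a side without a shock the corresponding restriction on $j$ is omitted.
\begin{enumerate}
\item \emph{Outside the window.} Suppose there is a shock on the right. Then $\si_\sR-\la_\sR\ge c\nu^2$ by \eqref{e:speeds}. For large $C_1$ the window therefore contains all sites counted in Lemma \ref{l:rare}, so $H\le\cH$. After a translation by $O(L+1)$ sites, Theorem \ref{t:speed} applies with $N\le C(\nu+E)$. Enlarging $C_1$, we get from \eqref{e:speed} and the Cauchy--Schwarz inequality
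\begin{equation}\label{e:outside}
\sum_{j/2>\si_\sR t+x_1}\Big(|z_j-z_j^\sR|^2+\nu|z_j-z_j^\sR|\Big)\le C\nu\qquad\text{for all }t\ge0 .
\end{equation}
The same holds on the left.

\item \emph{The energy balance.} For $i\in\{\sL,\sR\}$ let $\tilde z^i$ and $b_i$ be the constant values of $\bar z$ and $b$ beyond the respective fan. If there is a shock on that side, let $Z^i(t)$ be its front, centred at $x=0$ for $t=0$. Otherwise let $Z^i=\tilde z^i$. Define
\[
\tilde\cH(t)=\sum_{j\in\mathbb{Z}}\Big(b_j\eta_j-b_\sL h_j(Z_j^\sL|\tilde z_j^\sL)-b_\sR h_j(Z_j^\sR|\tilde z_j^\sR)\Big).
\]
The series converges, because $z$ and the fronts approach their limits exponentially. By \eqref{e:local} the subtracted terms obey conservation laws, and their fluxes at $\pm\infty$ cancel those in \eqref{e:blocal}. Thus $\ddt\tilde\cH=\sum\bar\pi_j$.

We claim that $|\tilde\cH-\cH|\le CE_*$. By \eqref{e:gamma}, the sum of $h_j(Z_j^\sR|\tilde z_j^\sR)$ over $j/2\le\si_\sR t+x_1$ is at most $C(\nu+\nu^2x_1)\le CE_*$. For $j/2>\si_\sR t+x_1$ we have $b_j=b_\sR$ and
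\[
\big|\eta_j-h_j(Z_j^\sR|\tilde z_j^\sR)\big|\le C\Big(|z_j-z_j^\sR|^2+\nu|z_j-z_j^\sR|+\nu|Z_j^\sR-z_j^\sR|\Big).
\]
By \eqref{e:outside} and \eqref{e:gamma} these terms sum to at most $C\nu$. The left side is analogous, and the claim follows.

Since $\cH(0)\le CE_*$, Lemma \ref{l:rare} now gives
\[
\cH(t)\le CE_*+C\int_0^t\nu^3(1+\nu^3t')^{-5/4}\big(\cH(t')+\nu\big)\dd t' .
\]
The kernel has integral $4$ over $(0,\infty)$. Gronwall's inequality yields $\cH(t)\le CE_*$ for all $t\ge0$.

\item \emph{Change of reference.} For $x\ge0$ we have $\Pi((x-C/\nu)/t)\le\la^0(x,t)\le\Pi(x/t)$. These are monotone functions of $x$ with oscillation at most $C\nu^2$. So the squared difference of $\la^0(j/2,t)$ and $\Pi(\lfloor j/2\rfloor/t)$ has sum at most $C\nu^3$. The same bound holds for $\la-\la^0$, which is $O(\nu^2\tau^{-1/2})$ on $O(\sqrt\tau/\nu)$ sites. By \eqref{e:tame}, the squared $\ell^2$-distance between $\bar z$ and the rarefaction part of $\RS$ is at most $C\nu$.

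Between the shocks and the ends of $W(t)$, the references $\bar z$ and $\RS$ differ by $O(\nu)$ on $O(x_1)$ sites. Finally, for bounded $\bar z,\hat z$ we have
\[
h_j(z|\hat z)=h_j(z|\bar z)+h_j(\bar z|\hat z)+\big(h_j'(\bar z)-h_j'(\hat z)\big)(z-\bar z)\le Ch_j(z|\bar z)+C|\bar z-\hat z|^2
\]
by \eqref{e:eta}. Together with step 2 and \eqref{e:outside}, this proves \eqref{e:riemann}.

\item \emph{Nucleation.} Suppose the first alternative of Theorem \ref{t:speed} holds at the right shock. For every $L'$, the $L'$ atoms behind $x=\si_\sR t$ then approach $u_\sR$, while $\RS=\tilde u_\sR$ there for large $t$. So the left-hand side of \eqref{e:riemann} is at least $L'\,\eta(u_\sR|\tilde u_\sR)$ for every $L'$, a contradiction. The left shock is treated in the same way.\qedhere
\end{enumerate}
\end{proof}

Since the bound \eqref{e:riemann} is small for small data, the global assumptions on $\Phi$ can be dropped in that case.

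\begin{corollary}\label{c:local}
Let $\Phi$ be any potential that is $C^5$ near $0$, with $\Phi''(0)>0$, $\Phi'''(0)=0$ and $\Phi^{(4)}(0)<0$, and let $A\ge1$. Then the conclusions of Theorem \ref{t:riemann} hold whenever $\nu\le A\min\{|r_\sL|,|r_\sR|\}$ and $E_*$ is sufficiently small. In particular they hold for the exact step data if $\nu$ is small.
\end{corollary}

\begin{proof}
Modify $\Phi$ outside a small neighbourhood of $0$ so that Assumption \ref{a:main} holds. Then \eqref{e:A} is satisfied for small $\nu$. By \eqref{e:riemann} and \eqref{e:eta}, the solution of the modified chain obeys $|r_\alpha(t)|\le C\sqrt{E_*}$ for all $\alpha$ and $t\ge0$. For small $E_*$ it never leaves the neighbourhood, and so it solves the original chain.
\end{proof}

\begin{thebibliography}{DKKZ96}

\bibitem[BK15]{BK15} T.~Buckmaster and H.~Koch, \emph{The Korteweg--de Vries equation at $H^{-1}$ regularity}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{32} (2015), 1071--1098.

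\bibitem[CEKS26]{CEKS26} G.~Chen, N.~Eun, M.-J. Kang, and Y.~Shen, \emph{$L^2$-contraction of shock waves for KdV-Burgers equation}, arXiv:2603.09263.

\bibitem[Daf79]{Daf79} C.~M. Dafermos, \emph{The second law of thermodynamics and stability}, Arch. Rational Mech. Anal. \textbf{70} (1979), 167--179.

\bibitem[DKKZ96]{DKKZ96} P.~Deift, S.~Kamvissis, T.~Kriecherbauer, and X.~Zhou, \emph{The Toda rarefaction problem}, Comm. Pure Appl. Math. \textbf{49} (1996), 35--83.

\bibitem[DiP79]{DiP79} R.~J. DiPerna, \emph{Uniqueness of solutions to hyperbolic conservation laws}, Indiana Univ. Math. J. \textbf{28} (1979), 137--188.

\bibitem[EMT18]{EMT18} I.~Egorova, J.~Michor, and G.~Teschl, \emph{Long-time asymptotics for the Toda shock problem: non-overlapping spectra}, Zh. Mat. Fiz. Anal. Geom. \textbf{14} (2018), 406--451.

\bibitem[FP04]{FP04} G.~Friesecke and R.~L. Pego, \emph{Solitary waves on Fermi-Pasta-Ulam lattices: IV. Proof of stability at low energy}, Nonlinearity \textbf{17} (2004), 229--251.

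\bibitem[Her11]{Her11} M.~Herrmann, \emph{Action minimising fronts in general FPU-type chains}, J. Nonlinear Sci. \textbf{21} (2011), 33--55.

\bibitem[HM19]{HM19} M.~Herrmann and K.~Matthies, \emph{Stability of high-energy solitary waves in Fermi-Pasta-Ulam-Tsingou chains}, Trans. Amer. Math. Soc. \textbf{372} (2019), 3425--3486.

\bibitem[HR10a]{HR10a} M.~Herrmann and J.~D.~M. Rademacher, \emph{Riemann solvers and undercompressive shocks of convex FPU chains}, Nonlinearity \textbf{23} (2010), 277--304.

\bibitem[HR10b]{HR10b} M.~Herrmann and J.~D.~M. Rademacher, \emph{Heteroclinic travelling waves in convex FPU-type chains}, SIAM J. Math. Anal. \textbf{42} (2010), 1483--1504. Numbering as in arXiv:0812.1712.

\bibitem[Ioo00]{Ioo00} G.~Iooss, \emph{Travelling waves in the Fermi-Pasta-Ulam lattice}, Nonlinearity \textbf{13} (2000), 849--866.

\bibitem[KV21]{KV21} M.-J. Kang and A.~F. Vasseur, \emph{Contraction property for large perturbations of shocks of the barotropic Navier--Stokes system}, J. Eur. Math. Soc. \textbf{23} (2021), 585--638.

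\bibitem[LeF02]{LeF02} P.~G. LeFloch, \emph{Hyperbolic systems of conservation laws: the theory of classical and nonclassical shock waves}, Birkh\"auser, Basel, 2002.

\bibitem[MN86]{MN86} A.~Matsumura and K.~Nishihara, \emph{Asymptotics toward the rarefaction waves of the solutions of a one-dimensional model system for compressible viscous gas}, Japan J. Appl. Math. \textbf{3} (1986), 1--13.

\bibitem[MV03]{MV03} F.~Merle and L.~Vega, \emph{$L^2$ stability of solitons for KdV equation}, Int. Math. Res. Not. (2003), no.~13, 735--753.

\bibitem[Miz09]{Miz09} T.~Mizumachi, \emph{Asymptotic stability of lattice solitons in the energy space}, Comm. Math. Phys. \textbf{288} (2009), 125--144.

\bibitem[NW23]{NW23} T.~Norton and C.~E. Wayne, \emph{Long-time approximations of small-amplitude, long-wavelength FPUT solutions}, arXiv:2306.14999.

\bibitem[VT24]{VT24} A.~Vainchtein and L.~Truskinovsky, \emph{When discrete fronts and pulses form a single family: FPU chain with hardening-softening springs}, arXiv:2401.16593.

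\end{thebibliography}
\end{document}
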